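\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{ass}{Assumption}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\allowdisplaybreaks

\title{Unique and Stable Recovery of an Obstacle from Backscattering Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the uniqueness question in the inverse backscattering problem for sound-soft obstacles. In every dimension $d\ge2$, the backscattering amplitude on any band of frequencies and any open set of directions determines an arbitrary compact obstacle with connected complement, up to a set of zero capacity. No convexity, smoothness or nontrapping condition is needed. In even dimensions the same data determine a $C^{1,1}$ obstacle together with an unknown Dirichlet, Neumann or Robin condition. In three dimensions we also give an inversion formula and a logarithmic stability estimate for star-shaped sound-soft obstacles. The proofs isolate the first term of the low-frequency expansion that is not analytic in the wave vector. On the complex null cone, its coefficient is the square of the Fourier transform of the equilibrium measure.
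\end{abstract}

\section{Introduction}
Let $D\subset\R^d$ ($d\ge2$) be a compact set whose complement $\Om$ is connected, and let $\Sp$ be the unit sphere. A plane wave with wave number $k>0$ and direction $\theta\in\Sp$ produces a total field $u=e^{ik\theta\cdot x}+u^s$ satisfying
\begin{equation}\label{eq:model}
\left\{\begin{aligned}
\Delta u+k^2u&=0,&&\text{in }\Om,\\
\mathcal Bu&=0,&&\text{on }\p\Om,\\
\p_ru^s-iku^s&=o(r^{-(d-1)/2}),&&\text{as }r=|x|\to\infty.
\end{aligned}\right.
\end{equation}
The obstacle is called sound-soft if $\mathcal Bu=u$, and sound-hard if $\mathcal Bu=\p_\nu u$. We normalize the far field pattern $u^\infty$ by the outgoing fundamental solution $\Phi_k$:
\[
u^s(x)=\Phi_k(x)\big(u^\infty(x/|x|;\theta,k)+o(1)\big),\qquad
\Phi_k(x)=\frac i4\Big(\frac{k}{2\pi|x|}\Big)^{d/2-1}H^{(1)}_{d/2-1}(k|x|).
\]
The \emph{backscattering amplitude} is
\[
b(k,\theta)=u^\infty(-\theta;\theta,k).
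\]
It is the echo recorded when the transmitter is also the receiver, as in monostatic radar, sonar and pulse-echo ultrasound.

The inverse backscattering problem asks whether $b$ determines $D$. We obtain three results. First, the answer is yes for all sound-soft obstacles in all dimensions (Theorem \ref{thm:soft}), with an explicit formula when $d=3$ (Theorem \ref{thm:formula}). Second, in even dimensions the answer is also yes for sound-hard and Robin obstacles, and the boundary condition need not be known (Theorem \ref{thm:general}). Third, star-shaped sound-soft obstacles in $\R^3$ depend on $b$ with a logarithmic modulus of continuity (Theorem \ref{thm:stab}).

The method comes from the work of Hong, Jin and Kian \cite{HJK} on variable-order subdiffusion. They continue a very small set of data analytically to zero frequency and expand the resolvent there in a Neumann series. The informative terms are singled out by their non-integer powers, and the strong maximum principle completes the argument. We follow the same steps, with the wave vector $\xi=k\theta$ as the variable. The Neumann series expresses $b$ through holomorphic functions of $\xi$ and one further scale $\tau(k)$. This scale behaves like $k^{d-2}$ for odd $d$ and like $k^{d-2}\log k$ for even $d$. It is not analytic in $\xi$, so its coefficient $q(\xi)$ can be read off from the data. The additional step is to evaluate $q$ at complex vectors $\zeta$ with $\zeta\cdot\zeta=0$. There the frequency vanishes although the incident wave is not constant, and
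\begin{equation}\label{eq:key}
q(\zeta)=\Big(\int e^{i\zeta\cdot x}\dd\mu_D(x)\Big)^2,
\end{equation}
where $\mu_D$ is the suitably normalized equilibrium measure of the sound-soft obstacle $D$. Taking a square root gives the electrostatic potential of $D$, whose positivity then identifies $D$.

We next describe earlier work. The classical uniqueness theorems of Schiffer \cite{LP} and of Kirsch and Kress \cite{KK} observe each incident wave in an open set of directions; see \cite{CK}. Their proofs begin with Rellich's lemma, which is unavailable when each wave is observed in only one direction. Results on obstacle backscattering have therefore relied mostly on high frequencies. Following Keller's geometrical optics analysis \cite{Ke}, Majda \cite{M1,M2} proved that backscattering determines a smooth strictly convex obstacle and, more generally, the convex hull of a smooth obstacle. Kress and Rundell \cite{KR} studied the problem near a disk. Haddar, Kusiak and Sylvester \cite{HKS} obtained convex sets that locate the scatterer, and Li and Liu \cite{LL} treated convex polyhedra. Li, Liu and Shi \cite{LLS} recovered convex obstacles together with their boundary conditions, and describe the general question as a long-standing open problem. We know of no earlier global uniqueness theorem for general nonconvex obstacles. The analogous problem for potentials \cite{ER,St,RU} is not treated here. Low-frequency expansions are classical \cite{DK}, and low-frequency moments have been used to reconstruct shapes from full far field patterns \cite{CD}. What appears to be new is that the backscattering amplitude alone contains the square \eqref{eq:key}.

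Section \ref{sec:main} contains the statements, Section \ref{sec:direct} the low-frequency analysis of \eqref{eq:model}, and Section \ref{sec:proofs} the proofs. Section \ref{sec:concl} lists what remains open. We write $B_r$ for the open ball of radius $r$ about the origin and $B=B_1$, so that $\Sp=\p B$. The dot product on $\C^d$ and the pairing $\la f,g\ra=\int_\Sp fg\dd s$ are bilinear, whereas adjoints refer to the Hermitian product of $L^2(\Sp)$. We put $e_\xi(x)=e^{i\xi\cdot x}$ and $\mathcal N=\{\zeta\in\C^d:\zeta\cdot\zeta=0\}$. Superscripts $1,2$ label the objects attached to two obstacles. Capacity is Newtonian for $d\ge3$ and logarithmic for $d=2$.

\section{Main results and discussions}\label{sec:main}
A dilation only rescales $k$ and $b$, so we assume throughout that all obstacles lie in $B_{1/2}$. Fix a nonempty open set $\Theta\subset\Sp$ and a sequence $\{k_j\}$ of distinct positive numbers with a positive accumulation point. Two obstacles have the same data if
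\begin{equation}\label{eq:data}
b^1(k_j,\theta)=b^2(k_j,\theta),\qquad\forall j\in\mathbb N,\ \forall\theta\in\Theta.
\end{equation}

\subsection{Uniqueness for sound-soft obstacles}
\begin{ass}\label{ass:soft}
$D$ is compact, $\Om=\R^d\setminus D$ is connected, and the boundary condition is $\chi u\in H^1_0(\Om)$ for all $\chi\in C_c^\infty(\R^d)$.
\end{ass}

\begin{theorem}\label{thm:soft}
Let $d\ge2$, and let $D^1$ and $D^2$ satisfy Assumption \ref{ass:soft}. If \eqref{eq:data} holds, then $D^1\setminus D^2$ and $D^2\setminus D^1$ have zero capacity. In particular, $D^1=D^2$ if every nonempty relatively open subset of either obstacle has positive capacity.
\end{theorem}

The last condition holds for the closure of any bounded open set, and also for screens and cracks. The obstacles may have any number of components and may trap rays. The conclusion is optimal, since changing $D$ by a set of zero capacity does not change $H^1_0(\Om)$.

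In three dimensions the main step of the proof is a formula. Let $h$ be the harmonic function in $\Om$ that vanishes on $D$ and tends to $1$ at infinity. The equilibrium measure $\mu_D$ is the measure on $D$ with $1-h(x)=\int(4\pi|x-y|)^{-1}\dd\mu_D(y)$.

\begin{theorem}\label{thm:formula}
Let $d=3$ and let Assumption \ref{ass:soft} hold. Then $b(k,\theta)=\sum_{n\ge0}\beta_n(\theta)k^n$ for small $k$. Let $p_\ell$ be the homogeneous harmonic polynomial whose restriction to $\Sp$ is the projection of $\beta_{\ell+1}$ onto the spherical harmonics of degree $\ell$. Then
\[
\Big(\int e^{i\zeta\cdot x}\dd\mu_D(x)\Big)^2=-4\pi i\sum_{\ell=0}^\infty p_\ell(\zeta)\qquad\text{for all small }\zeta\in\mathcal N.
\]
\end{theorem}

Thus the multipole moments of $\mu_D$ up to degree $\ell$ are obtained from $\beta_1,\dots,\beta_{\ell+1}$ by taking the square root of a power series.

\subsection{Unknown boundary conditions and stability}
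\begin{ass}\label{ass:general}
$D$ is the closure of a nonempty bounded open set with $C^{1,1}$ boundary, and $\Om$ is connected. The boundary is a disjoint union $\Sigma_0\cup\Sigma_1$, each part being a possibly empty union of components of $\p D$. The boundary condition is
\[
u=0\ \text{ on }\Sigma_0,\qquad \p_\nu u=\sigma u\ \text{ on }\Sigma_1,
\]
where $\nu$ is the unit normal pointing into $\Om$, and $\sigma\ge0$ is Lipschitz and independent of $k$.
\end{ass}

The sound-hard case is $\Sigma_0=\emptyset$ and $\sigma=0$.

\begin{theorem}\label{thm:general}
Let $d$ be even, and let two obstacles satisfy Assumption \ref{ass:general}. If \eqref{eq:data} holds, then $D^1=D^2$, $\Sigma_0^1=\Sigma_0^2$ and $\sigma^1=\sigma^2$.
\end{theorem}

In the plane this settles the problem for both classical boundary conditions, and hence for a perfectly conducting cylinder in either polarization. A sound-hard obstacle carries no static charge, so the identity \eqref{eq:key} gives no information about it. The proof instead uses all powers of $\log k$ to recover one complete scattering solution at each small frequency.

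For the stability estimate, fix $\rho\in(0,1/2)$. Let $\mathcal D_\rho$ be the class of compact sets $D\subset\R^3$ with $B_\rho\subset D\subset B_{1/2}$ that are star-shaped with respect to every point of $B_\rho$. We write $d_H$ for the Hausdorff distance.

\begin{theorem}\label{thm:stab}
Let $D^1,D^2\in\mathcal D_\rho$ be sound-soft, and let $k_*>0$ and $\varepsilon\in(0,1/2)$. If $|b^1-b^2|\le\varepsilon$ on $(0,k_*)\times\Sp$, then
\[
d_H(D^1,D^2)\le C|\log\varepsilon|^{-c},
\]
where $C,c>0$ depend only on $\rho$ and $k_*$.
\end{theorem}

Estimates of logarithmic type for star-shaped obstacles, from a full far field pattern, go back to Isakov \cite{Is}.

\subsection{Illustration of the theorems}
Consider the sound-soft ball in $\R^3$ with center $z$ and radius $R$. Its amplitude is $b(k,\theta)=e^{2ik\theta\cdot z}b_0(k)$, where $b_0(k)=-4\pi R+4\pi iR^2k+O(k^2)$. The right-hand side in Theorem \ref{thm:formula} is then $(4\pi Re^{i\zeta\cdot z})^2$. Its square root gives $h(x)=1-R/|x-z|$, which vanishes exactly on the sphere.

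Now hollow out the ball through a narrow opening. Cavities of different shapes behind the same opening give the same convex hull, so the convex hull theorem cannot distinguish them. Theorem \ref{thm:soft} does, even if no direction in $\Theta$ looks into the opening. In the plane, Theorem \ref{thm:general} applies, for example, to a horseshoe enclosing a second body. It determines both shapes and tells whether each body is soft or hard.

\section{Preliminaries on the direct problem}\label{sec:direct}
In this section, either Assumption \ref{ass:soft} or Assumption \ref{ass:general} is in force.

\subsection{Well-posedness of the direct problem}
The set $U=B\setminus D$ is connected. Let $V$ be the space of functions in $H^1(U)$ that satisfy the Dirichlet part of the boundary condition on $D$, and let $V_0$ consist of those that also vanish on $\Sp$. Put
\[
\mathfrak a(u,w)=\int_U\nabla u\cdot\nabla w\dd x+\int_{\Sigma_1}\sigma uw\dd s.
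\]
Under Assumption \ref{ass:soft} the boundary term is absent, and extension by zero embeds $V$ in $H^1(B)$. In both cases $V$ embeds compactly in $L^2(U)$, and $\mathfrak a$ is coercive on $V_0$.

\begin{lemma}\label{lem:direct}
Let $k>0$, and let $v$ solve $\Delta v+k^2v=0$ in $\R^d$. Then \eqref{eq:model} has a unique solution of the form $u=v+u^s$. Moreover, \eqref{eq:data} implies $b^1=b^2$ on $(0,\infty)\times\Sp$.
\end{lemma}
\begin{proof}
We recall the standard argument; see \cite{CK,Mc}. Let $\Lambda^+_k$ be the outgoing Dirichlet-to-Neumann map of the exterior of $B$. It is holomorphic in $k$ near $(0,\infty)$. The problem is equivalent to finding $u\in V$ such that
\[
\mathfrak a(u,w)-k^2\int_Uuw\dd x-\la\Lambda_k^+u,w\ra=\la\p_rv-\Lambda_k^+v,w\ra,\qquad\forall w\in V.
\]
The left-hand side satisfies a G\aa rding inequality, so it defines a Fredholm operator of index zero. This operator is injective by Rellich's lemma and the connectedness of $\Om$. Its inverse is therefore analytic in $k>0$. Hence $b$ is real-analytic in $\theta$ and in $k$, and we continue \eqref{eq:data} first in $\theta$ and then in $k$.
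\end{proof}

For small $\lambda\in\C$ and $f\in H^{1/2}(\Sp)$, there is a unique $u_f\in V$ with trace $f$ such that $\mathfrak a(u_f,w)=\lambda\int_Uu_fw$ for all $w\in V_0$. Set $\Lambda(\lambda)f=\p_ru_f|_\Sp$. Then
\begin{equation}\label{eq:DN}
\la\Lambda(\lambda)f,w\ra=\mathfrak a(u_f,w)-\lambda\int_Uu_fw\dd x,\qquad\forall w\in V.
\end{equation}
Let $\Lambda_0(\lambda)$ be the same map for the empty obstacle, and let $N(\lambda)=\Lambda(\lambda)-\Lambda_0(\lambda)$. We call an operator \emph{real} if it commutes with complex conjugation.

\begin{lemma}\label{lem:N}
Near $\lambda=0$, $N(\lambda)$ is a holomorphic family of bounded operators from $L^2(\Sp)$ to $H^1(\Sp)$. It is symmetric for $\la\cdot,\cdot\ra$, and real for real $\lambda$. We have $\Lambda(0)\ge0$. Moreover, $N(0)\ge0$ for a sound-soft obstacle and $N(0)\le0$ for a sound-hard one.
\end{lemma}
\begin{proof}
Symmetry, reality, $\Lambda(0)\ge0$ and holomorphy from $H^{1/2}$ to $H^{-1/2}$ follow from \eqref{eq:DN}. The difference of the two solutions with trace $f$ vanishes on $\Sp$ and solves the Helmholtz equation in $B\setminus\overline{B_{1/2}}$. By boundary regularity, $N(\lambda)$ is bounded from $H^{1/2}$ to $H^{5/2}$, locally uniformly in $\lambda$. By symmetry it is bounded from $H^{-5/2}$ to $H^{-1/2}$, and by interpolation from $H^{-1}$ to $H^1$. This proves the first claim.

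The signs follow from Dirichlet's principle. In the soft case, the extension of $u_f$ by zero competes with the harmonic extension of $f$ to $B$. In the hard case, the restriction of that harmonic extension to $U$ competes with $u_f$.
\end{proof}

\subsection{Representation of the backscattering amplitude}
Put $n=d/2-1$ and $c_d=\big(4(4\pi)^n\Gamma(n+1)\big)^{-1}$, so that $c_2=1/4$ and $c_3=1/(4\pi)$. The series for the Bessel functions in $H_n^{(1)}=J_n+iY_n$ give
\begin{equation}\label{eq:split}
\Phi_k=G_{k^2}+\tau(k)\,j_{k^2},\qquad
\tau(k)=\begin{cases}ic_dk^{d-2},&d\text{ odd},\\[2pt] c_dk^{d-2}\big(i-\frac2\pi\log k\big),&d\text{ even}.\end{cases}
\end{equation}
Here
\[
j_{k^2}(x)=\frac1{|\Sp|}\int_\Sp e^{ikx\cdot\omega}\dd\omega,\qquad
G_\lambda(x)=|x|^{2-d}g_1(\lambda|x|^2)+\lambda^{n}g_2(\lambda|x|^2)\log|x|,
\]
where $g_1,g_2$ are entire functions with real coefficients, and $g_2=0$ for odd $d$. The function $G_0$ is the Newtonian kernel if $d\ge3$. If $d=2$, then $G_0(x)=-\frac1{2\pi}(\log\frac{|x|}2+\gamma)$, where $\gamma$ is Euler's constant.

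Let $\cG(\lambda)$ and $\cJ(\lambda)$ be the operators on $L^2(\Sp)$ with kernels $G_\lambda(x-y)$ and $j_\lambda(x-y)$. They are entire in $\lambda$, symmetric, and real for real $\lambda$. Note that
\begin{equation}\label{eq:rankone}
\cJ(0)f=\la f,1\ra\,1.
\end{equation}
On spherical harmonics of degree $\ell$, the operator $\Lambda_0(0)$ acts as $\ell$ and $\cG(0)$ acts as $(2\ell+d-2)^{-1}$. The one exception is $d=2$, $\ell=0$, where $\cG(0)$ acts as $\log2-\gamma>0$. Consequently
\[
E:=\cG(0)^{-1}-\Lambda_0(0)\ \text{ is positive definite},\qquad \cG(0)^{-1}+N(0)=E+\Lambda(0).
\]

\begin{lemma}\label{lem:T}
There is $k_0>0$ such that
\[
T(\lambda)=N(\lambda)\big(I+\cG(\lambda)N(\lambda)\big)^{-1}
\]
is a holomorphic family of compact operators on $L^2(\Sp)$ for $|\lambda|<k_0^2$. It is symmetric, and it is real and self-adjoint for real $\lambda$. For real $v\in H^1(\Sp)$,
\begin{equation}\label{eq:min}
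\la T(0)v,v\ra=\min_{f}\big\{\la N(0)f,f\ra+\la\cG(0)^{-1}(v-f),v-f\ra\big\},
\end{equation}
where $f$ ranges over the real functions in $H^1(\Sp)$. The minimizer is $f=(I+\cG(0)N(0))^{-1}v$. In particular $T(0)\le N(0)$, and $T(0)\ge0$ if $N(0)\ge0$.
\end{lemma}
\begin{proof}
If $f+\cG(0)N(0)f=0$, then $f\in H^1(\Sp)$ and $(E+\Lambda(0))f=0$, so $f=0$. Since $N(0)$ is compact, $I+\cG(0)N(0)$ is invertible. A Neumann series then gives the inverse for small $\lambda$. Symmetry follows from $N(I+\cG N)^{-1}=(I+N\cG)^{-1}N$.

The functional in \eqref{eq:min} is strictly convex, because its quadratic part is $E+\Lambda(0)$. Its Euler equation $N(0)f=\cG(0)^{-1}(v-f)$ is solved by the stated $f$. The value there is $\la N(0)f,v\ra=\la T(0)v,v\ra$. Taking $f=v$ gives $T(0)\le N(0)$.
\end{proof}

Define
\[
\mu=T(0)1,\qquad m=\la\mu,1\ra,\qquad \widehat\mu(\xi)=\la\mu,e_\xi\ra,
\]
and
\begin{equation}\label{eq:h}
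h(x)=1-\int_\Sp G_0(x-y)\mu(y)\dd s(y),\qquad|x|>1.
\end{equation}

\begin{lemma}\label{lem:static}
\begin{itemize}
\item[\rm(a)] We have $m\ge0$. If $m=0$, then $\mu=N(0)1=0$; under Assumption \ref{ass:general}, the obstacle is then sound-hard.
\item[\rm(b)] Under Assumption \ref{ass:soft}, $h$ extends to a positive harmonic function in $\Om$ that satisfies the sound-soft condition. It tends to zero at every point of $\p\Om$ outside a set of zero capacity.
\end{itemize}
\end{lemma}
\begin{proof}
Let $f=(I+\cG(0)N(0))^{-1}1$, so that $\mu=N(0)f$ and $f=1-\cG(0)\mu$. Since $\Lambda_0(0)1=0$, formula \eqref{eq:min} becomes
\[
m=\la\Lambda(0)f,f\ra+\la E(1-f),1-f\ra\ge0.
\]
If $m=0$, then $f=1$, and so $\mu=0$. Also $\mathfrak a(u_f,u_f)=0$, and so $u_f\equiv1$. Under Assumption \ref{ass:general} this forces $\Sigma_0=\emptyset$ and $\sigma=0$. This proves (a).

The right-hand side of \eqref{eq:h} has trace $f$ on $\Sp$ and is harmonic in $B$. By the jump relation, its exterior radial derivative is $\Lambda_0(0)f+\mu=\Lambda(0)f$. Hence $u_f$, taken at $\lambda=0$, continues $h$ harmonically to $\Om$.

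As $|x|\to\infty$, we have $h\to+\infty$ if $d=2$ and $m>0$, and $h\to1$ otherwise. The weak maximum principle in $B_R\setminus D$, for large $R$, gives $h\ge0$. The strong maximum principle gives $h>0$.

For the last claim we use Kellogg's theorem \cite[Chapters 6 and 9]{HKM}. It states that if $h$ is harmonic in a bounded open set $U$ and $h-\varphi\in H^1_0(U)$ for some $\varphi\in H^1(U)\cap C(\overline U)$, then $h\to\varphi$ at all points of $\p U$ outside a set of zero capacity. We take $\varphi=(1-\chi)h$, where $\chi\in C_c^\infty(B)$ equals $1$ near $D$.
\end{proof}

For $k\ge0$, define the Herglotz operator on $L^2(\Sp)$ by
\[
\cH_kg(x)=|\Sp|^{-1/2}\int_\Sp e^{ikx\cdot\omega}g(\omega)\dd\omega.
\]
Then $\cJ(k^2)=\cH_k\cH_k^*$. For $0\le k<k_0$, the operator
\[
K(k)=\cH_k^*\,T(k^2)\,\cH_k
\]
is compact and self-adjoint. For $\xi\in\C^d$ with $\lambda=\xi\cdot\xi$ and $|\lambda|<k_0^2$, and for $t\in\C$, put
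\begin{equation}\label{eq:F}
F(\xi,t)=-\big\la\big(I+tT(\lambda)\cJ(\lambda)\big)^{-1}T(\lambda)e_\xi,\,e_\xi\big\ra
\end{equation}
whenever the inverse exists. If $\xi=k\theta$ is real, the inverse exists as soon as $I+tK(k)$ is invertible, and in particular for all nonreal $t$. Indeed, omitting the arguments, it equals $I-tT\cH(I+tK)^{-1}\cH^*$. Thus
\begin{equation}\label{eq:FK}
F(k\theta,t)=-\la Te_{k\theta},e_{k\theta}\ra+t\,\big\la T\cH(I+tK)^{-1}\cH^*Te_{k\theta},\,e_{k\theta}\big\ra.
\end{equation}
This function is meromorphic in $t\in\C$. Each of its poles has the form $-1/\kappa$, where $\kappa\ne0$ is an eigenvalue of $K(k)$.

The next lemma reduces scattering to an equation on a surrounding sphere, in the manner of Nachman \cite{Na}.

\begin{lemma}\label{lem:rep}
Let $0<k<k_0$, and let $u=v+u^s$ be as in Lemma \ref{lem:direct}. Then
\begin{equation}\label{eq:far}
u^\infty(\omega)=-\la\psi,e_{-k\omega}\ra,\qquad \psi=\big(I+\tau(k)T(k^2)\cJ(k^2)\big)^{-1}T(k^2)v.
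\end{equation}
In particular, $b(k,\theta)=F(k\theta,\tau(k))$.
\end{lemma}
\begin{proof}
Let $f=u|_\Sp$ and $\psi=N(k^2)f$. Let $\widetilde u$ equal $u$ outside $B$, and let it be the solution of the Helmholtz equation with trace $f$ inside $B$. Its radial derivative jumps by $\psi$ across $\Sp$, and $\widetilde u-v$ is outgoing. Therefore
\[
\widetilde u(x)=v(x)-\int_\Sp\Phi_k(x-y)\psi(y)\dd s(y),
\]
which gives the formula for $u^\infty$. Taking the trace and using \eqref{eq:split}, we get $(I+\cG N)f=v-\tau\cJ\psi$. Hence $\psi=T(v-\tau\cJ\psi)$. Since $\operatorname{Im}\tau(k)>0$, we can solve for $\psi$.
\end{proof}

\subsection{Low-frequency expansions}
The data give $F(\xi,t)$ only for $t=\tau(|\xi|)$. We now separate the two variables. With $\lambda=\xi\cdot\xi$, $T=T(\lambda)$ and $\cJ=\cJ(\lambda)$, define
\[
q(\xi)=\begin{cases}
\big\la\big(I+c_d^2\lambda^{d-2}(T\cJ)^2\big)^{-1}T\cJ Te_\xi,\,e_\xi\big\ra,&d\text{ odd},\\[3pt]
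\la T\cJ Te_\xi,\,e_\xi\ra,&d\text{ even}.
\end{cases}
\]
This function is holomorphic near $0\in\C^d$. For $\zeta\in\mathcal N$ we have $\lambda=0$. Then \eqref{eq:rankone} and the symmetry of $T(0)$ give
\begin{equation}\label{eq:square}
q(\zeta)=\la T(0)e_\zeta,1\ra\,\la T(0)1,e_\zeta\ra=\widehat\mu(\zeta)^2,\qquad\zeta\in\mathcal N.
\end{equation}

\begin{theorem}\label{thm:odd}
Let $d$ be odd. There is a function $a$, holomorphic near $0\in\C^d$, such that
\begin{equation}\label{eq:oddexp}
b(k,\theta)=a(k\theta)+ic_dk^{d-2}q(k\theta)
\end{equation}
for small $k>0$. Thus $b(\cdot,\theta)$ extends holomorphically to a disk about $0$ that is independent of $\theta$, and there
\begin{equation}\label{eq:parity}
b(k,\theta)-b(-k,-\theta)=2ic_dk^{d-2}q(k\theta).
\end{equation}
In particular, $b^1=b^2$ implies $q^1=q^2$ near $0\in\C^d$.
\end{theorem}
\begin{proof}
For $A=T\cJ$ and small $\tau$, we have $(I+\tau A)^{-1}=(I-\tau^2A^2)^{-1}(I-\tau A)$. Moreover, $\tau(k)^2=-c_d^2\lambda^{d-2}$ is a polynomial in $\xi=k\theta$. Inserting this in \eqref{eq:F} gives \eqref{eq:oddexp}, with
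\[
a(\xi)=-\big\la(I+c_d^2\lambda^{d-2}A^2)^{-1}Te_\xi,\,e_\xi\big\ra.
\]
Since $d-2$ is odd, \eqref{eq:parity} follows. So $b$ determines $q$ near $0$ in $\R^d$, and hence near $0$ in $\C^d$.
\end{proof}

In even dimensions the logarithm separates the variables completely. The proof visits the other sheets of $\log k$; relations between these sheets are familiar in the theory of resonances, see for example \cite{CH}.

\begin{theorem}\label{thm:even}
Let $d$ be even, let $b^1=b^2$, and let $k_0$ be admissible in Lemma \ref{lem:T} for both obstacles. Then for all $0<k<k_0$ and $\theta\in\Sp$,
\[
F^1(k\theta,\cdot)=F^2(k\theta,\cdot)
\]
as meromorphic functions on $\C$. In particular, $q^1=q^2$ near $0\in\C^d$.
\end{theorem}
\begin{proof}
Fix $\theta$. On the half-plane $\operatorname{Re}z<\log k_0$, put $t(z)=c_de^{(d-2)z}(i-\frac2\pi z)$. For each obstacle,
\[
z\mapsto I+t(z)T(e^{2z})\cJ(e^{2z})
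\]
is a holomorphic family of compact perturbations of the identity, and it is invertible for real $z$. By the analytic Fredholm theorem, it is invertible outside a discrete set. By Lemma \ref{lem:rep},
\begin{equation}\label{eq:sheets}
F^1(e^z\theta,t(z))=F^2(e^z\theta,t(z))
\end{equation}
for real $z$. Hence \eqref{eq:sheets} holds wherever both operators are invertible.

Fix $k\in(0,k_0)$ and take $z_j=\log k-2\pi ij$ for $j=0,1,2,\dots$. Then $e^{z_j}=k$ and
\[
t_j:=t(z_j)=\tau(k)+4ij\,c_dk^{d-2}.
\]
These numbers are not real, so both operators are invertible at $z_j$. Thus $W(t)=F^1(k\theta,t)-F^2(k\theta,t)$ vanishes at every $t_j$.

Since $K(k)$ is self-adjoint, $\|(I+tK(k))^{-1}\|\le|t|/\operatorname{Im}t$ in the upper half-plane. By \eqref{eq:FK}, the function $W(t)/t^2$ is bounded and holomorphic for $\operatorname{Im}t>y_0:=\frac12c_dk^{d-2}$. The zeros of such a function, unless it vanishes identically, satisfy the Blaschke condition
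\[
\sum_j\frac{\operatorname{Im}t_j-y_0}{1+|t_j|^2}<\infty;
\]
see \cite[Chapter II]{Ga}. Here the sum diverges like the harmonic series, so $W\equiv0$. The last claim follows from $q(k\theta)=\p_tF(k\theta,0)$.
\end{proof}

The final lemma of this section is used only for Theorem \ref{thm:general}.

\begin{lemma}\label{lem:top}
Let Assumption \ref{ass:general} hold. For all small $k>0$, the largest eigenvalue $\kappa$ of $K(k)$ is positive and simple. It has a normalized real-analytic eigenfunction $g$ with $g(-\theta)=\overline{g(\theta)}$, and
\begin{equation}\label{eq:res}
\operatorname*{Res}_{t=-1/\kappa}F(k\theta,t)=-|\Sp|\,g(-\theta)^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $\Pi$ be the orthogonal projection onto the constants. In operator norm, $\cH_k=\cH_0+k\dot\cH+O(k^2)$, where $\cH_0=|\Sp|^{1/2}\Pi$ and $\dot\cH1=0$. If $m>0$, then $K(k)\to\cH_0^*T(0)\cH_0=m\Pi$ as $k\to0$. The first claim then follows from the min-max principle.

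Suppose that $m=0$. By Lemma \ref{lem:static}, the obstacle is sound-hard and $T(0)1=N(0)1=0$. By Lemmas \ref{lem:N} and \ref{lem:T}, $T(0)\le N(0)\le0$. Taking $f=1$ and $w=1$ in \eqref{eq:DN}, with and without the obstacle, gives
\[
\la N(\lambda)1,1\ra=-\lambda|B\setminus D|+\lambda|B|+O(\lambda^2)=\lambda|D|+O(\lambda^2).
\]
Now $T=N-N(I+\cG N)^{-1}\cG N$ and $N(\lambda)1=O(\lambda)$. Hence $\la T'(0)1,1\ra=|D|$. Since $T(0)\cH_0=0$ and $\cH_0^*T(0)=0$, we obtain
\[
k^{-2}K(k)\longrightarrow|D|\,\Pi+\dot\cH^*T(0)\dot\cH\qquad\text{as }k\to0.
\]
The last term is nonpositive and annihilates the constants. So the limit has exactly one positive eigenvalue, counted with multiplicity, and the min-max principle applies again.

Define $\mathcal Cg(\theta)=\overline{g(-\theta)}$. Since $\cH_k\mathcal Cg=\overline{\cH_kg}$ and $T(k^2)$ is real, $K(k)$ commutes with $\mathcal C$. We may therefore choose the phase of $g$ so that $\mathcal Cg=g$. The function $g$ lies in the range of $\cH_k^*$, so it is real-analytic. The eigenvalue equation reads
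\begin{equation}\label{eq:eig}
\la T\cH g,e_{-k\omega}\ra=|\Sp|^{1/2}\kappa\,g(\omega),\qquad\omega\in\Sp.
\end{equation}
Thus the projection of $\cH^*Te_{k\theta}$ onto the eigenspace is $|\Sp|^{1/2}\kappa\,\overline{g(\theta)}\,g$. Its contribution to \eqref{eq:FK} is
\[
\frac{t\kappa^2}{1+t\kappa}\,|\Sp|\,\overline{g(\theta)}\,g(-\theta),
\]
and the remaining terms are holomorphic at $t=-1/\kappa$. This gives \eqref{eq:res}.
\end{proof}

\section{Proof of main results}\label{sec:proofs}
Let $\Om_*$ be the unbounded component of $\Om^1\cap\Om^2$. Note that $\p\Om_*\subset\p\Om^1\cup\p\Om^2$.

\subsection{Proof of Theorem \ref{thm:soft}}
\noindent\textbf{Step 1: the static potentials agree.}
By Lemma \ref{lem:direct}, $b^1=b^2$. By Theorem \ref{thm:odd} or Theorem \ref{thm:even}, $q^1=q^2$ near $0\in\C^d$. Then \eqref{eq:square} gives
\[
\big(\widehat\mu^1(\zeta)-\widehat\mu^2(\zeta)\big)\big(\widehat\mu^1(\zeta)+\widehat\mu^2(\zeta)\big)=0\qquad\text{for all small }\zeta\in\mathcal N.
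\]
Taking $\zeta=0$ and using Lemma \ref{lem:static}(a), we find $m^1=m^2$. If this number is zero, then $\mu^1=\mu^2=0$.

Otherwise the second factor does not vanish near $0$, so the first one vanishes for all small $\zeta\in\mathcal N$. Replacing $\zeta$ by $s\zeta$ and expanding in $s$ gives
\[
\la\mu^1-\mu^2,(\zeta\cdot x)^\ell\ra=0,\qquad\forall\zeta\in\mathcal N,\ \forall\ell\ge0.
\]
The polynomials $(\zeta\cdot x)^\ell$, $\zeta\in\mathcal N$, span a nonzero $O(d)$-invariant subspace of the homogeneous harmonic polynomials of degree $\ell$. By irreducibility, they span all of them. Hence $\mu^1=\mu^2$ in this case too. By \eqref{eq:h}, $h^1=h^2$ outside $B$, and by analyticity $h^1=h^2$ in $\Om_*$.

\medskip
\noindent\textbf{Step 2: the obstacles agree.}
Let $Z=\Om^1\cap\p\Om_*$. This set is relatively closed in $\Om^1$ and is contained in $\p\Om^2$. If $y\in Z$ and $x\to y$ within $\Om_*$, then
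\[
h^2(x)=h^1(x)\to h^1(y)>0.
\]
By Lemma \ref{lem:static}(b), applied to $D^2$, the set $Z$ has zero capacity. Removing a relatively closed set of zero capacity from a connected open set leaves it connected \cite[Chapter 2]{HKM}. So $\Om^1\setminus Z$ is connected. The nonempty set $\Om_*$ is both open and relatively closed in $\Om^1\setminus Z$, and therefore equals it. It follows that
\[
D^2\setminus D^1\subset\Om^1\setminus\Om_*=Z.
\]
The same argument applies to $D^1\setminus D^2$. These two differences are relatively open in $D^2$ and $D^1$ respectively, which gives the last assertion. \qed

\subsection{Proof of Theorem \ref{thm:formula}}
By Lemma \ref{lem:static}(b), the function \eqref{eq:h} is the function $h$ of Section \ref{sec:main}. So $\mu\dd s$ and $\mu_D$ have the same Newtonian potential outside $B$. They therefore have the same integrals against harmonic polynomials, and $\widehat\mu(\zeta)=\int e_\zeta\dd\mu_D$ for $\zeta\in\mathcal N$.

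Expand $a=\sum a_\ell$ and $q=\sum q_\ell$ in homogeneous polynomials. By \eqref{eq:oddexp},
\[
\beta_{\ell+1}=a_{\ell+1}+\frac i{4\pi}q_\ell\qquad\text{on }\Sp.
\]
By parity, $a_{\ell+1}$ is orthogonal to the spherical harmonics of degree $\ell$. Write $q_\ell=\widetilde q_\ell+(\xi\cdot\xi)r_\ell$, with $\widetilde q_\ell$ harmonic and $r_\ell$ of degree $\ell-2$. Then $p_\ell=\frac i{4\pi}\widetilde q_\ell$, and $q_\ell=\widetilde q_\ell$ on $\mathcal N$. Summing over $\ell$ and using \eqref{eq:square} proves the formula. \qed

\subsection{Proof of Theorem \ref{thm:general}}
\noindent\textbf{Step 1: a common solution at every small frequency.}
Fix a small $k>0$. For $\iota=1,2$, let $\kappa^\iota$ and $g^\iota$ be given by Lemma \ref{lem:top}. By Lemma \ref{lem:direct} and Theorem \ref{thm:even}, $F^1(k\theta,\cdot)=F^2(k\theta,\cdot)$ for all $\theta$. By \eqref{eq:res}, this function has a pole at $-1/\kappa^1$ for some $\theta$. Hence $\kappa^1$ is an eigenvalue of $K^2(k)$, and $\kappa^1\le\kappa^2$. By symmetry, $\kappa^1=\kappa^2=:\kappa$.

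Comparing residues gives $(g^1-g^2)(g^1+g^2)=0$ on $\Sp$. Both factors are real-analytic and $\Sp$ is connected. After a change of sign we thus have $g^1=g^2=:g$.

Let $v$ be the entire solution given by the integral defining $\cH_kg$, and let $u_k^\iota$ be the corresponding total field for the obstacle $D^\iota$. Since $T\cJ T\cH g=\kappa T\cH g$, the density in \eqref{eq:far} is $\psi=(1+\tau\kappa)^{-1}T\cH g$. By \eqref{eq:eig}, both obstacles produce the far field pattern
\[
-\frac{|\Sp|^{1/2}\kappa}{1+\tau(k)\kappa}\,g.
\]
Rellich's lemma and analyticity now give
\begin{equation}\label{eq:common}
u_k^1=u_k^2\quad\text{in }\Om_*.
\end{equation}
This function is not identically zero. Otherwise $v$ would be an entire outgoing solution, hence zero, contrary to $Kg\ne0$.

\medskip
\noindent\textbf{Step 2: the obstacles agree.}
We use Schiffer's argument in the orthogonality form due to Ramm \cite{Ra}. By $W^{2,r}$ regularity with $r>d$ \cite[Section 2.4]{Gr}, we have $u_k^\iota\in C^1(\overline{\Om^\iota})$. For distinct small $k,l>0$, put
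\[
X^\iota=\overline{u_l^\iota}\,\nabla u_k^\iota-u_k^\iota\,\nabla\overline{u_l^\iota},\qquad\text{so that}\quad \operatorname{div}X^\iota=(l^2-k^2)\,u_k^\iota\,\overline{u_l^\iota}.
\]
The boundary condition gives $X^\iota\cdot\nu=0$ on $\p D^\iota$, and \eqref{eq:common} gives $X^1=X^2=:X$ in $\Om_*$.

The boundary of $\Om_*$ may be irregular, so we use a cutoff. Let $\delta^\iota=\operatorname{dist}(\cdot,D^\iota)$. Choose a smooth $\chi:\R\to[0,1]$ with $\chi(s)=0$ for $s\le1/2$ and $\chi(s)=1$ for $s\ge1$. Put $\eta_\epsilon=\chi(\delta^1/\epsilon)\chi(\delta^2/\epsilon)$. The layer $L^\iota_\epsilon=\{0<\delta^\iota<\epsilon\}$ has measure $O(\epsilon)$. In this layer, $\nabla\delta^\iota$ is the normal at the nearest point of $\p D^\iota$. By the continuity of $X^\iota$,
\[
\int_{\Om_*}|X\cdot\nabla\eta_\epsilon|\dd x\le C\sum_{\iota=1}^2\sup_{L_\epsilon^\iota}|X^\iota\cdot\nabla\delta^\iota|\longrightarrow0\qquad\text{as }\epsilon\to0.
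\]
The field $\eta_\epsilon X$ vanishes near $\p\Om_*$. We apply the divergence theorem to it and let $\epsilon\to0$. This gives
\[
\int_{\Om_*\cap B}\operatorname{div}X\dd x=\int_\Sp X\cdot x\dd s=\int_{\Om^1\cap B}\operatorname{div}X^1\dd x.
\]
Therefore
\[
\int_{\Om^1\setminus\Om_*}u_k^1\,\overline{u_l^1}\dd x=0\qquad\text{whenever }k\ne l.
\]
Suppose that $D^2\not\subset D^1$. Then $\Om^1\setminus\Om_*$ contains the nonempty open set $(\operatorname{int}D^2)\setminus D^1$. No $u_k^1$ vanishes identically there, since it is analytic and nonzero in the connected set $\Om^1$. We obtain uncountably many nonzero orthogonal functions in the separable space $L^2(\Om^1\setminus\Om_*)$, which is impossible. So $D^2\subset D^1$, and by symmetry $D^1=D^2$.

\medskip
\noindent\textbf{Step 3: the boundary conditions agree.}
Now $u_k^1=u_k^2$ satisfies both boundary conditions. If $\Sigma_0^1\ne\Sigma_0^2$ or $\sigma^1\ne\sigma^2$, its Cauchy data vanish on an open piece of the boundary. Its extension by zero across that piece solves the Helmholtz equation. By analyticity $u_k^1\equiv0$, contrary to Step 1. \qed

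\subsection{Proof of Theorem \ref{thm:stab}}
The positive constants $C,c$ depend only on $\rho$ and $k_*$, and may change from line to line. It suffices to consider small $\varepsilon$. We use the two-constants theorem \cite[Section 4.3]{Rn} in the following form. If a holomorphic function is bounded by $C$ on a fixed disk and by $\varepsilon$ on a fixed real interval in it, then it is bounded by $C\varepsilon^c$ on the concentric disk of half the radius.

\medskip
\noindent\textbf{Step 1: uniform bounds.}
Since $V_0\subset H^1_0(B)$ and $D\subset B_{1/2}$, the proof of Lemma \ref{lem:N} bounds $N(\lambda)$ for $|\lambda|\le1$ independently of $D$. By Lemma \ref{lem:T}, $0\le T(0)\le N(0)$. Hence
\[
(I+\cG(0)N(0))^{-1}=I-\cG(0)T(0)
\]
is uniformly bounded, and the Neumann series of Section \ref{sec:direct} converge uniformly in $D$. So there is an absolute constant $r>0$ such that $b(\cdot,\theta)$ and $q$ are holomorphic and uniformly bounded for $|k|<r$ and $|\xi|<r$, respectively. Also $\|\mu\|_{L^2(\Sp)}\le C$.

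Comparison with the balls $B_{1/2}$ and $B_\rho$ gives
\begin{equation}\label{eq:compare}
1-\frac1{2|x|}\le h(x)\le1-\frac\rho{|x|}\qquad\text{in }\Om.
\end{equation}
Since $h(x)=1-m/(4\pi|x|)+O(|x|^{-2})$, it follows that $m\ge4\pi\rho$.

\medskip
\noindent\textbf{Step 2: the potentials far from the obstacles.}
The two-constants theorem gives $|b^1-b^2|\le C\varepsilon^c$ for $|k|\le r/2$. By \eqref{eq:parity} and the maximum modulus principle in $k$, we get $|q^1-q^2|\le C\varepsilon^c$ for real $|\xi|\le r/2$. Applying the two-constants theorem in each of the three variables in turn extends this bound to a fixed neighborhood of $0$ in $\C^3$. By Step 1, $|\widehat\mu^1+\widehat\mu^2|\ge c$ on a smaller fixed neighborhood. Hence \eqref{eq:square} gives
\[
|\widehat\mu^1(\zeta)-\widehat\mu^2(\zeta)|\le C\varepsilon^c,\qquad\zeta\in\mathcal N,\ |\zeta|\le c.
\]
Let $\omega,\omega'\in\Sp$ be orthogonal. Cauchy's estimates on the complex line through $\omega+i\omega'\in\mathcal N$ yield
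\[
\big|\big\la\mu^1-\mu^2,(x\cdot\omega+ix\cdot\omega')^\ell\big\ra\big|\le C^{\ell+1}\ell!\,\varepsilon^c.
\]
For $x\in\Sp$, Laplace's formula says that the average of $(x\cdot\omega+ix\cdot\omega')^\ell$ over $\omega'\perp\omega$ is the Legendre polynomial $P_\ell(x\cdot\omega)$. Moreover $|P_\ell|\le1$ on $[-1,1]$, and $|R\omega-x|^{-1}=\sum_\ell R^{-\ell-1}P_\ell(x\cdot\omega)$ for $R>1$. By \eqref{eq:h},
\begin{equation}\label{eq:eta}
\sup_{|y|\ge2}|h^1-h^2|\le\sum_{\ell\ge0}2^{-\ell}\min\{C,\,C^{\ell+1}\ell!\,\varepsilon^c\}\le\eta:=C\exp\big(-c|\log\varepsilon|^{1/2}\big).
\end{equation}
The last inequality follows by splitting the sum at $\ell=|\log\varepsilon|^{1/2}$.

\medskip
\noindent\textbf{Step 3: propagation to the boundary.}
Write $D^\iota=\{s\omega:\omega\in\Sp,\ 0\le s\le R^\iota(\omega)\}$. Then $d_H(D^1,D^2)\le\sup_\Sp|R^1-R^2|$. Fix $\omega$, and suppose without loss of generality that $\delta=R^2(\omega)-R^1(\omega)>0$. Put $x^\iota=R^\iota(\omega)\omega$.

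For $t>0$, the ball $B(x^\iota+t\omega,\rho t)$ lies in $\Om^\iota$. Indeed, suppose a point $y$ of this ball belonged to $D^\iota$, and let $s=t/R^\iota(\omega)\ge t$. Then $x^\iota=(y+sz)/(1+s)$ for some $z\in B_\rho$. Star-shapedness would make $x^\iota$ an interior point of $D^\iota$, which it is not. In particular, with $y_t=x^2+t\omega=x^1+(t+\delta)\omega$,
\[
B(y_t,\rho t)\subset\Om^1\cap\Om^2.
\]
We now make three estimates for $0<t<1$.

First, we use the three-ball inequality \cite{KM}. If $w$ is harmonic and $|w|\le1$ in $B(y,4R)$, then $\sup_{B(y,2R)}|w|\le C(\sup_{B(y,R)}|w|)^\vartheta$, with an absolute $\vartheta\in(0,1)$. Let $t_j=4(1-\rho/4)^j$ and $R_j=\rho t_j/4$. Then $B(y_{t_{j+1}},R_{j+1})\subset B(y_{t_j},2R_j)$, and the first of these balls lies in $\{|y|\ge2\}$. Iterating from \eqref{eq:eta} bounds $|h^1-h^2|$ by $C\eta^{\vartheta^j}$ on $B(y_{t_j},R_j)$. Thus, for some $p=p(\rho)>0$,
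\[
|h^1(y_t)-h^2(y_t)|\le C\eta^{(t/4)^p}.
\]

Second, the gradient estimate for positive harmonic functions gives $|\p_s\log h^1(x^1+s\omega)|\le3/(\rho s)$. By \eqref{eq:compare}, $h^1(x^1+2\omega)\ge3/4$. Integrating from $s=t+\delta$ to $s=2$ gives
\[
h^1(y_t)\ge c\,\delta^{3/\rho}.
\]

Third, $D^2$ contains a cone with vertex $x^2$ whose aperture and height depend only on $\rho$. The boundary H\"older estimate under an exterior cone condition \cite[Theorem 8.27]{GT} gives $h^2(y_t)\le Ct^\alpha$ for some $\alpha=\alpha(\rho)>0$.

Together these give
\[
\delta^{3/\rho}\le C\big(t^\alpha+\eta^{(t/4)^p}\big).
\]
The choice $t=|\log\eta|^{-1/(2p)}$ yields $\delta\le C|\log\eta|^{-c}$. By \eqref{eq:eta}, this proves the theorem. \qed

\section{Conclusion}\label{sec:concl}
Backscattering data determine every sound-soft obstacle with connected complement in every dimension, up to a set of zero capacity. In even dimensions they also determine sound-hard and Robin obstacles together with the boundary condition. In both cases, a term of the low-frequency expansion that is not analytic in the wave vector leads to an operator of rank one, and a symmetric kernel of rank one can be recovered from its diagonal. The argument does not settle the sound-hard problem in odd dimensions. There the static term \eqref{eq:square} vanishes, and there is no logarithm to separate the monopole from the dipoles. It also leaves open the three-dimensional Maxwell problem, and recovery from $|b|$ alone.

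\end{document}
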